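# $C^1$ rigidity and Zariski closures of $\mathbf H^{p,q}$-convex cocompact groups in every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho:\Gamma\to\mathrm{PO}(p,q)$ be $\mathbf H^{p,q-1}$-convex cocompact, with $\partial_\infty\Gamma\cong S^{p-1}$. Bogachev conjectured that if $p>q$ and the limit set is $C^1$, then $\rho$ is Fuchsian, and proved this for $q=3$ and for odd $p$. We settle the conjecture in all signatures. Its only counterexamples are uniform lattices of the quaternionic and octonionic hyperbolic planes. For arbitrary $p,q$ we also classify the $C^{1,1}$ limit sets and, with no regularity assumption, the Zariski closures. The last step of that classification shows that $\mathbf H^{4,2}$ has no compact quotient.

## 1. Introduction

Let $p\ge2$ and $q\ge1$. Let $\Gamma$ be a Gromov hyperbolic group with $\partial_\infty\Gamma\cong S^{p-1}$, and let $\rho:\Gamma\to \mathrm{PO}(p,q)$ be $\mathbf H^{p,q-1}$-convex cocompact. Its proximal limit set $\Lambda$ lies in the space $\mathrm{Ein}(\mathbb R^{p,q})$ of isotropic lines.

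Let $W$ be the linear span of $\Lambda$. By Lemma 2.2, $W$ has signature $(p,q')$ with $q'\le q$, and $W^\perp$ is negative definite. We call $\rho$ *Fuchsian* if $q'=1$, or equivalently if it preserves a totally geodesic copy of $\mathbf H^p$.

### Previous results

Bogachev [Bog, Conjecture 1.1] conjectured that $\rho$ is Fuchsian whenever $p>q\ge2$ and $\Lambda$ is a $C^1$ submanifold. This was known in the following cases:

- for $q=2$, by Glorieux–Monclair [GM];
- when all tangent spaces of $\Lambda$ are spacelike, by Monclair [Mon, Theorem 3.11];
- for $q=3$, and for odd $p$, by Bogachev [Bog, Theorems 1.2 and 1.3].

The case of even $p$ and $q\ge4$ is left open in [Bog]. The possible Zariski closures were known for $q=2$ [GM, Proposition 3.3]. For $p=2$ they are governed by the theory of maximal representations [BIW].

There is also a family of examples with smooth limit set. For $n\ge2$, the isometries of the hyperbolic space $\mathbf H^n_{\mathbb K}$ act on traceless self-adjoint matrices. This embeds $\partial_\infty\mathbf H^n_{\mathbb K}$ as a *Veronese sphere* (§2.2), in the following signatures.

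| $\mathbb K$ | $\mathbb R$ | $\mathbb C$ | $\mathbb H$ | $\mathbb O$ ($n=2$) |
|---|---|---|---|---|
| $(p,q')$ | $(n,\ n(n+1)/2)$ | $(2n,\ n^2)$ | $(4n,\ 2n^2-n)$ | $(16,10)$ |

We call $\rho$ *Veronese* if $\Lambda\subset\mathrm{Ein}(W)$ is such a sphere and $\Gamma$ acts on it, with finite kernel, as a uniform lattice of $\mathrm{Isom}(\mathbf H^n_{\mathbb K})$. The complex examples are due to Monclair [Mon], and Stamatiou [Sta] treats $\mathbb K=\mathbb R,\mathbb C,\mathbb H$. Thus the counterexample in signature $(8,6)$ below is already implicit in [Sta]. We add the octonionic example, but our main contribution is that the list is complete.

### New results

**Theorem A.** *If $\Lambda$ is a $C^1$ submanifold, then one of the following holds:*

1. *$\rho$ is Fuchsian;*
2. *$\rho$ is Veronese;*
3. *$q'>p$, and every tangent space of $\Lambda$ is totally isotropic.*

**Corollary B.** *Let $p\ge q$. Then $\Lambda$ is $C^1$ if and only if $\rho$ is Fuchsian or is a Veronese representation associated with $\mathbf H^2_{\mathbb C}$, $\mathbf H^2_{\mathbb H}$ or $\mathbf H^2_{\mathbb O}$. These three types occur exactly when, respectively,*
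$$(p,q)=(4,4);\qquad p=8,\ 6\le q\le 8;\qquad p=16,\ 10\le q\le16 .$$
*In particular, Bogachev's conjecture is false in the eight signatures $(8,6)$, $(8,7)$, $(16,10),\dots,(16,15)$, and true in all others.*

Alternative 3 of Theorem A is flexible. For example, it contains the Hitchin representations into $\mathrm{SO}(2,3)$ [Lab]. The next theorem gives the exact Hölder threshold at which rigidity holds in all signatures.

**Theorem C.** *For all $p,q$, the limit set is $C^{1,1}$ if and only if $\rho$ is Fuchsian or Veronese. For every $p\ge2$ and $0<\alpha<1$ there is an example with $q=p(p+1)/2+1$ that has a $C^{1,\alpha}$ limit set and is neither Fuchsian nor Veronese.*

Both theorems rest on an analysis of the Zariski closure that needs no regularity.

**Theorem D.** *For all $p,q$, either $\rho$ is Veronese, or the Zariski closure of the image of $\Gamma$ in $\mathrm{PO}(W)$ contains the identity component of $\mathrm{PO}(W)$.*

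To prove Theorem D we must exclude the groups $G_2$ and $\mathrm{Spin}(4,3)$. Together with a theorem of Kassel–Tholozan [KT], the same argument gives the following.

**Theorem E.** *For odd $n\ge3$, no discrete subgroup of $\mathrm{PO}(n+1,n)$ acts properly discontinuously and cocompactly on $\mathbf H^{n+1,n-1}$. In particular, $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$ have no compact quotients.*

The space $\mathbf H^{4,2}$ is the smallest case left open by the obstruction of Kassel–Morita–Tholozan [KMT]. Kobayashi conjectured that it has no compact quotient, and Li [Li] proved this for subgroups of $G_2$.

Theorem A and Corollary B are proved in §§2–4, Theorem C in §5, and Theorems D and E in §6. We do not determine whether alternative 3 has non-Veronese examples when $3\le p<q\le p(p+1)/2$.

## 2. Negative spheres

### 2.1. Preliminaries

Let $V=\mathbb R^{p,q}$. A *negative sphere* is a subset $\Lambda\subset\mathrm{Ein}(V)$, homeomorphic to $S^{p-1}$, that has a lift on which distinct points pair negatively. Let $C\subset V\setminus\{0\}$ be the cone of positive multiples of such a lift. It is unique up to sign.

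By [DGK, Theorem 1.24], a representation is $\mathbf H^{p,q-1}$-convex cocompact if and only if it is $P_1$-Anosov with negative limit set. So the limit set of $\rho$ is a negative sphere, equivariantly homeomorphic to $\partial_\infty\Gamma$. The action of $\Gamma$ on it is minimal, and is cocompact on triples of distinct points [KB, Bow].

Fix a splitting $V=V_+\oplus V_-$ with $\langle(a,b),(a',b')\rangle=a\cdot a'-b\cdot b'$. The following graph description is from [BK, §3] and [Bog, Lemma 2.4].

**Lemma 2.1.** *The cone $C$ is the graph of the map $\Phi:V_+\setminus\{0\}\to V_-$, $\Phi(v)=|v|\varphi(v/|v|)$, where $\varphi:S^{p-1}\to S^{q-1}$ satisfies*
$$|\varphi(u)-\varphi(u')|<|u-u'|\qquad(u\ne u').\tag{2.1}$$
*If $\Lambda$ is $C^1$ or $C^{1,1}$, then so is $\varphi$.*

*Proof.* Normalize the lift to lie in $S^{p-1}\times S^{q-1}$. It is continuous, because its sign is locally determined by its pairing with one fixed vector of $C$. On $S^{p-1}\times S^{q-1}$ we have
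$$2\langle(u,w),(u',w')\rangle=|w-w'|^2-|u-u'|^2 .$$
So the projection of the lift to $S^{p-1}$ is injective. It is onto by invariance of domain, and (2.1) follows. If $\Lambda$ is $C^1$, its tangent vectors satisfy $|\dot w|\le|\dot u|$, so this projection is a diffeomorphism. ∎

**Lemma 2.2.** *The orthogonal complement of the span of $\Lambda$ is negative definite.*

*Proof.* Suppose that $(a,b)\neq0$ is orthogonal to $\Lambda$ and $|a|\ge|b|$. With $u=a/|a|$, (2.1) gives the contradiction $2|a|=b\cdot(\varphi(u)-\varphi(-u))<2|a|$. ∎

In §§3–4 we use only the following hypothesis.

**(H)** $\Lambda$ is a negative sphere spanning $V=\mathbb R^{p,q}$, and $\Delta<\mathrm O(V)$ is an unbounded subgroup that preserves $C$ and acts minimally on $\Lambda$.

Given $\rho$, we obtain (H) by taking $V=W$, writing $q$ for $q'$, and letting $\Delta$ consist of the restrictions to $W$ of the lifts of elements of $\rho(\Gamma)$ that preserve $C$.

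Under (H), let $G$ be the identity component, in the usual topology, of the real Zariski closure of $\Delta$. The subgroup $\Delta_0=\Delta\cap G$ is normal of finite index in $\Delta$, and Zariski dense in $G$.

**Lemma 2.3.** *The group $\Delta_0$ acts minimally on $\Lambda$, acts irreducibly on $V$, and contains a proximal element. The commutant of $G$ consists of scalars, and $G$ is semisimple.*

*Proof.* The $\Delta$-translates of a $\Delta_0$-minimal set form a finite partition of $\Lambda$ into closed sets. Since $\Lambda$ is connected, $\Delta_0$ acts minimally.

Choose $g_k\in\Delta_0$ with $\|g_k\|\to\infty$ and $g_k/\|g_k\|\to R$. The image of $R$ is totally isotropic and is spanned by $R(C)\subset C\cup\{0\}$. It is therefore a single line belonging to $\Lambda$. The same holds for the adjoint $R^*=\lim g_k^{-1}/\|g_k\|$. So $R$ is a multiple of $\langle\,\cdot\,,y\rangle x$ with $x,y\in C$. Replacing $g_k$ by $\gamma g_k$ for a suitable $\gamma\in\Delta_0$, we may assume $[x]\ne[y]$. Then $R$ has a simple nonzero eigenvalue, so $g_k$ is proximal for large $k$.

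Let $U\ne0$ be a $\Delta_0$-invariant subspace. The set $\Lambda\cap\mathbb P(U^\perp)$ is closed, invariant and not all of $\Lambda$, so it is empty. Hence $x\in R(U)\subset U$. By minimality $\Lambda\subset\mathbb P(U)$, so $U=V$.

An endomorphism commuting with $G$ preserves the attracting line of a proximal element. It thus has a real eigenvalue, and is scalar by irreducibility. The Lie algebra of $G$ is reductive because it acts faithfully and irreducibly. Its center consists of traceless scalars, so is zero. ∎

### 2.2. Veronese spheres

Let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H,\mathbb O\}$ have real dimension $d$. Let $n\ge2$, with $n=2$ if $\mathbb K=\mathbb O$. Let $J$ be the Jordan algebra of matrices
$$A=\begin{pmatrix}B&b\\-b^*&c\end{pmatrix},\qquad B=B^*\in M_n(\mathbb K),\quad b\in\mathbb K^n,\quad c\in\mathbb R .$$
On its traceless part $J^0_{\mathbb K,n}$ put $\langle A,A'\rangle=-\operatorname{Re}\operatorname{tr}(AA')$. Then $\langle A,A\rangle=2|b|^2-\operatorname{tr}B^2-(\operatorname{tr}B)^2$. So the signature is $(dn,\ n+dn(n-1)/2)$, as in the table.

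We use the classical Jordan model of $\mathbf H^n_{\mathbb K}$ (see [Mos, §19] for $\mathbb O$). The group $\mathrm{Isom}_0(\mathbf H^n_{\mathbb K})$ acts by automorphisms of $J$. The boundary of $\mathbf H^n_{\mathbb K}$ is the set of lines of square-zero elements of $J^0_{\mathbb K,n}$. These lines are spanned by the matrices
$$A_u=\begin{pmatrix}uu^*&u\\-u^*&-1\end{pmatrix},\qquad u\in S^{dn-1}\subset\mathbb K^n ,$$
which a maximal compact subgroup permutes transitively.

The *Veronese sphere* is the set of lines $[A_u]$. It is a real analytic submanifold, and it spans $J^0_{\mathbb K,n}$ because the matrices $uu^*$ span the Hermitian matrices. It is a negative sphere, by transitivity and the formula
$$\langle A_u,A_{e_1}\rangle=2\operatorname{Re}u_1-|u_1|^2-1=-|1-u_1|^2 .$$

By Lemma 2.3, $J^0_{\mathbb K,n}$ is an irreducible proximal representation of $\mathrm{Isom}_0(\mathbf H^n_{\mathbb K})$. The logarithmic gap between the first two singular values of an element is therefore a positive multiple of the distance by which it moves the base point. So the restriction to a uniform lattice is $P_1$-Anosov, with the Veronese sphere as limit set, and hence is convex cocompact. This remains true after adding a trivial negative definite summand. Uniform lattices exist by [Bor].

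## 3. A dichotomy for the Zariski closure

Assume (H). We show that either $G$ is transitive on $\mathrm{Ein}(V)$, or $\Lambda$ is a Veronese sphere. We use the standard structure theory of real semisimple groups [Kn].

### 3.1. Notation

By Benoist [Ben, Theorem 1.2], the closed cone generated by the Jordan projections of a Zariski dense subgroup of $G$ has nonempty interior. So there are $g\in\Delta_0$ and a Cartan subspace $\mathfrak a\subset\mathfrak g$ such that
$$g=m\exp h .$$
Here $h\in\mathfrak a$ is annihilated by no restricted root and no nonzero restricted weight of $V$, and $m$ lies in the compact factor $M$ of the centralizer $M\exp\mathfrak a$ of $\mathfrak a$.

All roots and weights below are restricted. We call them positive if they are positive on $h$. Write $V=V_>\oplus V_0\oplus V_<$ according to the sign of the weights, and put $V_{\le}=V_0\oplus V_<$. The weight spaces $V_\chi$ and $V_{\chi'}$ are orthogonal unless $\chi+\chi'=0$.

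Let $\lambda$ be the highest weight and $\mathcal W$ the Weyl group. The lowest weight is $-\lambda$, so $-\lambda\in\mathcal W\lambda$. Every weight has norm at most $|\lambda|$. Since $G$ contains a proximal element, $\dim V_\lambda=1$.

The lines $V_{\lambda}$ and $V_{-\lambda}$ are the attracting and repelling lines of $g$. They belong to $\Lambda$, because $\Lambda$ is closed, invariant and spans $V$. Choose
$$x\in V_\lambda\cap C,\qquad y\in V_{-\lambda}\cap C,\qquad\langle x,y\rangle=-1 .$$
The Lie algebra $\mathfrak m$ of $M$ annihilates $x$, and $mx=x$ because $g$ preserves $C$. The orbit $X=G[x]$ is a compact submanifold of $\mathrm{Ein}(V)$. By minimality, $\Lambda\subset X$.

Every nonzero vector of a root space $\mathfrak g_\beta$ belongs to an $\mathfrak{sl}_2$-triple whose neutral element is the coroot $\beta^\vee$. Hence, for $\beta>0$, the map $Z\mapsto Zx$ on $\mathfrak g_{-\beta}$ is injective if $\lambda(\beta^\vee)>0$, and is zero otherwise. Put
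$$\mathfrak u=\bigoplus_{\lambda(\beta^\vee)>0}\mathfrak g_{-\beta},\qquad T=\mathfrak gx=\mathbb Rx\oplus\mathfrak ux .$$
Then $T$ is the tangent space at $x$ of the cone over $X$. It is the sum of its intersections with the weight spaces, and
$$T\cap V_\chi\neq0,\ \chi\ne\lambda\quad\Longrightarrow\quad\lambda-\chi\text{ is a root}.\tag{3.1}$$
By the Bruhat decomposition, the points of $X$ not orthogonal to $y$ are exactly the points $[\exp(Z)x]$ with $Z\in\mathfrak u$.

### 3.2. Two consequences of negativity

**Lemma 3.1.** *Let $\chi\neq\lambda$ be a positive weight and $0\neq v\in V_\chi$. There is $z\in C$ with*
$$z\in x+v+V_{\le}\qquad\text{and}\qquad\langle v,z\rangle>0 .$$
*Moreover $V_>\subset T$, and if $\Lambda$ is $C^1$ then $V_>\subset T_xC$.*

*Proof.* Let $E=\{x,y\}^\perp$, and for $w\in E$ put $z(w)=x+w+\frac12\langle w,w\rangle y$. The set $S=\{w\in E: z(w)\in C\}$ is homeomorphic to $\Lambda\setminus\{[y]\}$ and contains $0$. For distinct $w,w'\in S$,
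$$\langle w-w',w-w'\rangle=-2\langle z(w),z(w')\rangle>0.\tag{3.2}$$

Choose an $M$-invariant orthogonal splitting $V_0=V_0^+\oplus V_0^-$ into a positive and a negative definite part. The subspace $F=V_0^-\oplus(V_<\cap E)$ is nonpositive and $g$-invariant, and $\dim E/F=p-1$. By (3.2) the projection $S\to E/F$ is injective. Its image is open by invariance of domain.

The linear map $e^{-\lambda(h)}g|_E$ maps $S$ onto itself and has spectral radius less than $1$. So the image of $S$ is a neighborhood of $0$ invariant under an expanding map. It is therefore all of $E/F$.

Thus $v+f\in S$ for some $f\in F$. By (3.2), $0<2\langle v,f\rangle+\langle f,f\rangle\le2\langle v,f\rangle$. So $z=z(v+f)$ has the required properties.

The positive powers of $g$ are bounded on $V_{\le}$. With $\varepsilon_k=e^{-k(\lambda-\chi)(h)}\to0$, we obtain points
$$e^{-k\lambda(h)}g^kz=x+\varepsilon_k\bigl(m^kv+o(1)\bigr)\in C .$$
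Along a subsequence $m^k\to1$. So $v$ is tangent at $x$ to every $C^1$ submanifold containing $C$. This proves the last two assertions. ∎

**Lemma 3.2.** *If $\mu\in\mathcal W\lambda$ and $\mu\ne-\lambda$, then $V_\mu\subset T$.*

*Proof.* By Lemma 3.1, it suffices to prove that $V_{-\mu}\subset T$ for each positive $\mu\in\mathcal W\lambda\setminus\{\lambda\}$. Let $v$ span the line $V_\mu$, and let $z$ be as in Lemma 3.1. Since $v\in T$, we have $v=Yx$ for some $Y\in\mathfrak g_{\mu-\lambda}$. Now
$$|2\mu-\lambda|^2=|\lambda|^2+2|\lambda-\mu|^2>|\lambda|^2,$$
so $2\mu-\lambda$ is not a weight and $Yv=0$.

Put $z'=\exp(-Y)z$. We have $\exp(-Y)(x+v)=x$ and $\exp(Y)v=v$, and $Y$ preserves $V_\le$. Hence
$$z'\in x+V_{\le},\qquad\langle v,z'\rangle=\langle v,z\rangle>0 .$$

Since $[z']\in X$, we can write $z'=\exp(Z)x$ with $Z=\sum Z_\beta\in\mathfrak u$ and $Z_\beta\in\mathfrak g_{-\beta}$. Among the roots with $Z_\beta\ne0$, choose one minimizing $\beta(h)$. The component of $z'$ of weight $\lambda-\beta$ is $Z_\beta x\neq0$, so $\beta(h)\ge\lambda(h)$.

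It follows that $Z^kx\in V_{-\lambda}$ for all $k\ge2$. Therefore $\langle v,Zx\rangle=\langle v,z'\rangle\ne0$. So $T$ contains a vector with nonzero component in the line $V_{-\mu}$, and hence contains that line. ∎

### 3.3. Higher rank

**Proposition 3.3.** *Suppose that $G$ has real rank at least $2$. Then $T=x^\perp$, the group $G$ is transitive on $\mathrm{Ein}(V)$, and $\dim V_>=\min(p,q)$.*

*Proof.* We have $T\subset x^\perp$. Both $T$ and $T^\perp$ are invariant under $\mathfrak a$ and under the positive root spaces. Suppose that $T^\perp\ne\mathbb Rx$. Choose a nonzero $w\in T^\perp\cap V_\chi$ with $\chi\ne\lambda$ and $\chi(h)$ maximal.

The simple root spaces generate the sum of the positive root spaces, whose common kernel in $V$ is $V_\lambda$. So $\mathfrak g_\alpha w\ne0$ for some simple root $\alpha$. By maximality, $\chi=\lambda-\alpha$. Since $|\chi|\le|\lambda|$, the integer $k=\lambda(\alpha^\vee)$ is positive.

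*Case $k=1$.* Then $\chi=s_\alpha\lambda$, so $-\chi\in\mathcal W\lambda\setminus\{-\lambda\}$. Lemma 3.2 gives $V_{-\chi}\subset T$, contradicting $w\perp T$.

*Case $k\ge2$.* We first check that $s_\alpha\lambda=\lambda-k\alpha$ is not $-\lambda$. Otherwise, for every weight $\nu$, the forms $\lambda-\nu$ and $\nu+\lambda$ would be nonnegative combinations of simple roots with sum $k\alpha$. All weights would then be multiples of $\alpha$. This is impossible, since the weights of a faithful module span $\mathfrak a^*$.

By Lemma 3.2 and (3.1), $k\alpha$ is a root. So $k=2$. Choose nonzero $Y\in\mathfrak g_\alpha$ and $Z\in\mathfrak g_{-2\alpha}$. The vector $Zx$ is nonzero and has eigenvalue $-2$ for $\alpha^\vee$. By $\mathfrak{sl}_2$-theory, $Y^2Zx\ne0$.

On the other hand $Yx=0$, so $Y^2Zx=[Y,[Y,Z]]x$, where $[Y,[Y,Z]]\in\mathfrak m\oplus\mathfrak a$. For $H\in\mathfrak a$, the Killing form $\mathsf B$ satisfies
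$$\mathsf B(H,[Y,[Y,Z]])=\alpha(H)\,\mathsf B(Y,[Y,Z])=0 .$$
So $[Y,[Y,Z]]$ lies in $\mathfrak m$ and annihilates $x$, a contradiction.

Hence $T=x^\perp$. So $X$ is open and closed in the connected manifold $\mathrm{Ein}(V)$, which gives transitivity.

Finally, $V_0\subset T$. So each nonzero vector of $V_0$ has the form $Zx$ with $Z\in\mathfrak g_{-\lambda}$. Since $\lambda(\lambda^\vee)=2$, the vector $Z^2x\in V_{-\lambda}$ is nonzero, and $\langle Zx,Zx\rangle=-\langle x,Z^2x\rangle\ne0$. Thus $V_0$ is definite or zero, which means that $\dim V_>=\min(p,q)$. ∎

### 3.4. Rank one

**Proposition 3.4.** *Suppose that $G$ has real rank one. Then either $q=1$ and $G=\mathrm{SO}_0(p,1)$, or $(V,\Lambda,G)$ is isomorphic to one of the models of §2.2. If $\Delta$ comes from $\rho$, then $\rho$ is Fuchsian or Veronese.*

*Proof.* A compact ideal of $\mathfrak g$ lies in $\mathfrak m$. It annihilates $x$, and hence all of $V$ by irreducibility. So $\mathfrak g$ is simple, and is the Lie algebra of $\mathrm{Isom}(\mathbf H^n_{\mathbb K})$ for some $\mathbb K$ and $n\ge2$. Its positive roots are $\alpha$ if $\mathbb K=\mathbb R$, and $\alpha,2\alpha$ otherwise.

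Let $\beta$ be the largest root, $j=\lambda(\beta^\vee)$ and $0\ne Z\in\mathfrak g_{-\beta}$. Then $Z^jx$ spans $V_{-\lambda}$, so
$$0\neq\langle Z^jx,x\rangle=(-1)^j\langle x,Z^jx\rangle .$$
Thus $j$ is even. Hence $\lambda=k\alpha$ for a positive integer $k$, which is even if $2\alpha$ is a root.

The $\alpha$-string through $\lambda$ shows that $\alpha$ is a weight. By Lemma 3.1 and (3.1), either $k=1$ or $(k-1)\alpha$ is a root. Parity excludes $k=3$. So either $\lambda=\alpha$ and $\mathbb K=\mathbb R$, or $\lambda=2\alpha$.

An irreducible module with one-dimensional highest weight space is determined by $\lambda$. Indeed, given two such modules with highest vectors $x,x'$, the submodule of their sum generated by $(x,x')$ has one-dimensional $\lambda$-weight space. It is therefore the graph of an isomorphism.

For $\lambda=\alpha$ we obtain the standard module $\mathbb R^{n,1}$. The module $J^0_{\mathbb K,n}$ satisfies (H) and is not the standard module. By what we have just proved, its highest weight is $2\alpha$. So $V$ is isomorphic to $\mathbb R^{n,1}$ or to $J^0_{\mathbb K,n}$, and $X$ corresponds to the boundary sphere of that model.

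By Lemma 2.3, the invariant forms agree up to a scalar. This scalar is positive, because $\Lambda\subset X$ and every triple in a negative set satisfies $\langle z_1,z_2\rangle\langle z_2,z_3\rangle\langle z_3,z_1\rangle<0$. So $\Lambda\subset X$ are both negative spheres, and they coincide by Lemma 2.1.

Now suppose that $\Delta$ comes from $\rho$. Since $W^\perp$ is definite, $\Gamma\to\mathrm{PO}(W)$ has finite kernel and discrete image. The image normalizes $G$, whose centralizer consists of scalars. So $\Gamma$ acts properly discontinuously by isometries on $\mathbf H^n_{\mathbb K}$. It acts cocompactly on triples of boundary points, hence cocompactly on $\mathbf H^n_{\mathbb K}$. ∎

## 4. $C^1$ limit sets

*Proof of Theorem A.* Restrict to $W$ and write $q$ for $q'$. By Proposition 3.4 we may assume that $G$ has rank at least $2$, so that $q\ge2$.

By Lemma 3.1 and Proposition 3.3, $T_xC$ contains a totally isotropic subspace of dimension $\min(p,q)$. The set of points of $\Lambda$ with this property is invariant, and it is closed because $\Lambda$ is $C^1$. By minimality it is all of $\Lambda$.

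If $q>p$, then every $T_zC$ is totally isotropic, since it has dimension $p$. This is alternative 3.

If $q\le p$, we conclude with the submersion argument of [Bog, Proposition 3.2] and [Li]. A totally isotropic $q$-plane projects onto $V_-$. Since $T_zC$ is the graph of $d\Phi$, the map $\Phi$ is a submersion. So the image of $\varphi$ is open and closed in the connected sphere $S^{q-1}$. It therefore contains two antipodal points, contradicting (2.1). ∎

*Proof of Corollary B.* Alternative 3 cannot occur when $p\ge q$. In the table, $q'\le p$ holds exactly when $n=2$ and $\mathbb K\neq\mathbb R$, giving $(4,4)$, $(8,6)$ and $(16,10)$. By §2.2, these examples have analytic limit sets and exist for every $q\ge q'$. They are not Fuchsian, since $q'>1$. ∎

The classification of the spheres in this proof used only (H). It therefore also applies to groups with parabolic elements and to nondiscrete groups.

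## 5. $C^{1,1}$ limit sets

### 5.1. Rigidity in Theorem C

Fuchsian and Veronese limit sets are analytic. Conversely, suppose that $\Lambda$ is $C^{1,1}$ and that $\rho$ is neither Fuchsian nor Veronese. Restrict to $W$. By §§3–4, we have $q>p$, the group $G$ is transitive on $\mathrm{Ein}(V)$, and $d\Phi$ is everywhere a linear isometric embedding. We reach a contradiction by rescaling at a point of differentiability, as in proofs of Mostow rigidity.

**Step 1. There is $u\in S^{p-1}$ at which $d\Phi$ is differentiable and $B=d^2\Phi_u$ satisfies $B(\xi,\xi)\ne0$ for all nonzero $\xi\in u^\perp\subset V_+$.**

Fix $u_0\in S^{p-1}$ and put $o=\varphi(u_0)+\varphi(-u_0)$. Inequality (2.1) says that $\varphi(u)\cdot\varphi(u')>u\cdot u'$ for $u\neq u'$. So the $1$-homogeneous function $f=o\cdot\Phi$ is positive. Its gradient does not vanish, and $\nu=\nabla f/|\nabla f|$ is a Lipschitz map from $S^{p-1}$ to itself.

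By Rademacher's theorem and the area formula, there is $a\in S^{p-1}$ such that, at every point of $\nu^{-1}(a)$, the map $d\Phi$ is differentiable and $d\nu$ is invertible. Let $u\in S^{p-1}$ maximize $(a\cdot u)/f(u)$, with maximum $c>0$. The function $v\mapsto cf(v)-a\cdot v$ is nonnegative and vanishes at $u$. So $\nu(u)=a$, and the Hessian $o\cdot B$ of $f$ at $u$ is positive semidefinite.

If $\xi\in u^\perp$ and $B(\xi,\xi)=0$, then $\xi$ lies in the kernel of this Hessian. Hence $d\nu_u(\xi)=0$ and $\xi=0$.

**Step 2. The rescaled pairing converges to a polynomial.**

Put $z(v)=(v,\Phi(v))$. For $a,b\in u^\perp$, put $\xi=b-a$ and $c_t(s)=d\Phi_{u+t(a+s\xi)}(t\xi)$. Then $|c_t(s)|=|t\xi|$, and $\int_0^1c_t=\Phi(u+tb)-\Phi(u+ta)$. Hence
$$-2\langle z(u+ta),z(u+tb)\rangle=|t\xi|^2-\Big|\int_0^1c_t\Big|^2=\frac12\int_0^1\!\!\int_0^1|c_t(s)-c_t(s')|^2\,ds\,ds' .$$
Uniformly in $s,s'$, we have $c_t(s)-c_t(s')=t^2(s-s')B(\xi,\xi)+o(t^2)$. Therefore
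$$-t^{-4}\langle z(u+ta),z(u+tb)\rangle\longrightarrow F(b-a)\quad(t\to0),\qquad F(\xi)=\tfrac1{24}|B(\xi,\xi)|^2 .\tag{5.1}$$
By Step 1, the polynomial $F$ is positive on $u^\perp\setminus\{0\}$.

**Step 3. There is a continuous map $w:u^\perp\to C$ with $-\langle w(a),w(b)\rangle=F(b-a)$.**

Fix distinct $a_1,a_2,a_3\in u^\perp$. By cocompactness on triples, there are $t_k\to0$ and $\gamma_k\in\Delta$ such that, for $w_k(a)=t_k^{-2}\gamma_kz(u+t_ka)$, the lines $[w_k(a_i)]$ converge to three distinct points of $\Lambda$. By (5.1), the three products $\|w_k(a_i)\|\,\|w_k(a_j)\|$ with $i<j$ have positive finite limits. So $w_k(a_i)$ converges to a vector $z_i\in C$.

The linear form $\ell=-\langle\,\cdot\,,z_1+z_2+z_3\rangle$ is positive on $C$, so it is comparable to the norm there. The same holds for $\ell_k=-\langle\,\cdot\,,\sum_iw_k(a_i)\rangle$, uniformly for large $k$. Since $\ell_k(w_k(a))\to\sum_iF(a-a_i)>0$, each sequence $w_k(a)$ stays in a compact subset of $C$. Its limit $w(a)$ along a fixed nonprincipal ultrafilter satisfies
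$$-\langle w(a),w(b)\rangle=F(b-a),\qquad\ell(w(a))=\sum_iF(a-a_i).$$

In particular $w$ is locally bounded. Any limit point $w'$ of $w(b)$ as $b\to a$ lies in $C$, is orthogonal to $w(a)$, and satisfies $\ell(w')=\ell(w(a))$. So $w'=w(a)$, and $w$ is continuous.

**Step 4. Conclusion.**

The map $a\mapsto[w(a)]$ is injective, since $F>0$ away from $0$. Its image $U$ is open in $\Lambda$ by invariance of domain.

We claim that a homogeneous polynomial vanishing on $U$ vanishes on $\mathrm{Ein}(V)$. Finitely many $\Delta_0$-translates of $U$ cover $\Lambda$. So a finite product of translates of the polynomial vanishes on $\Delta_0[x]$, and hence on $G[x]=\mathrm{Ein}(V)$. This is a connected analytic manifold, so one of the factors vanishes on it. The claim follows.

In particular, $V$ has a basis of vectors $w(b_j)$. Each $\langle w(a),w(b_j)\rangle$ is polynomial in $a$, so $w$ is a polynomial map. The image of $(t,a)\mapsto tw(a)$ thus has Zariski closure of dimension at most $p$. By the claim, this closure contains the isotropic cone, which has dimension $p+q-1>p$. This is a contradiction. ∎

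### 5.2. Sharpness in Theorem C

Write $\lambda_1\ge\lambda_2\ge\cdots$ for the logarithms of the moduli of the eigenvalues. We use two known results.

- **Zhang–Zimmer [ZZ, Theorem 1.14].** Let $\rho:\Gamma\to\mathrm{PGL}_N(\mathbb R)$ be irreducible, $P_1$-Anosov and $P_p$-Anosov, with $\partial_\infty\Gamma$ a $(p-1)$-manifold and limit maps $\xi^i$. Suppose that $\xi^1(a)+\xi^1(b)+\xi^{N-p}(c)$ is direct for all distinct $a,b,c$. Then the limit set is $C^{1,\alpha}$ whenever $0<\alpha<1$ and $1+\alpha<\inf_\gamma\frac{\lambda_1-\lambda_{p+1}}{\lambda_1-\lambda_p}(\rho(\gamma))$. The infimum is over elements of infinite order.
- **Kassel [Kas, Theorem 1.4].** Let $\rho_0$ be the inclusion into a reductive group of a convex cocompact subgroup of a rank one reductive subgroup. Given $\varepsilon>0$, the Cartan projections of all $\rho$ near $\rho_0$ satisfy $\|\mu(\rho(\gamma))-\mu(\rho_0(\gamma))\|\le\varepsilon\|\mu(\rho_0(\gamma))\|+O(1)$.

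Let $\Gamma<\mathrm{SO}_0(p,1)$ uniformize a closed manifold containing an embedded two-sided totally geodesic hypersurface. Let $\rho_0$ be its representation on $V=J^0_{\mathbb R,p}\oplus\mathbb Re$, where $e$ is a fixed negative vector. The subgroup $\mathrm{SO}_0(p-1,1)$ fixes $e$ and the traceless part of $\operatorname{diag}(1,0,\dots,0)$. These two vectors span a negative definite plane. Bending [JM] by the rotations $R_t$ of this plane gives representations $\rho_t$. They are convex cocompact for small $t$ [DGK, Corollary 1.25].

For small $t\ne0$ the limit set of $\rho_t$ spans $V$. Indeed, by continuity its span has codimension at most one, so otherwise $\rho_t$ would preserve a line. Consider two adjacent components of the complement of the lifted hypersurface in $\mathbf H^p$. Their stabilizers are Zariski dense in $\mathrm{SO}_0(p,1)$, and they act through $\rho_0$ and $R_t\rho_0R_t^{-1}$. Their only invariant lines are $\mathbb Re$ and $\mathbb RR_te$ respectively, and these differ. So $\rho_t$ is irreducible by Lemma 2.3. It is neither Fuchsian nor Veronese, because $q'=p(p+1)/2+1$.

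The first $p+1$ logarithmic singular values of $\rho_0(\gamma)$ are $2l,l,\dots,l,0$, where $l$ is the displacement of the base point of $\mathbf H^p$. By Kassel's estimate, $\rho_t$ is $P_p$-Anosov for small $t$. Applied to powers, the estimate also shows that the infimum above tends to $2$ as $t\to0$.

Finally, $\xi^p(c)$ is a totally isotropic $p$-plane. So $\xi^{N-p}(c)=\xi^p(c)^\perp$ is a nonpositive subspace of $\xi^1(c)^\perp$. By (3.2), $\xi^1(a)+\xi^1(b)$ meets $\xi^1(c)^\perp$ in a positive line. The sum is therefore direct, and the theorem of Zhang–Zimmer applies. ∎

## 6. The exceptional transitive groups

### 6.1. An obstruction

We consider two flag manifolds $X$ of a group $G$.

**(a)** $G=\mathrm O(n+1,n)$ with $n\ge3$ odd, and $X$ is the space of totally isotropic $n$-planes, embedded in $\mathbb P(\bigwedge^n\mathbb R^{n+1,n})$.

**(b)** $G<\mathrm{SO}(3,4)$ is the split group $G_2$, $X=\mathrm{Ein}(\mathbb R^{3,4})$, and $n=2$.

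In both cases the ambient vector space has an invariant symmetric form. Two points of $X$ are *transverse* when their pairing is nonzero. The group $G$ is transitive on transverse pairs.

**Theorem 6.1.** *Let $\Lambda\subset X$ be homeomorphic to $S^n$ and consist of pairwise transverse points. In case (b), assume that $\Lambda$ is negative. Then the stabilizer of $\Lambda$ in $G$ does not act cocompactly on triples of distinct points of $\Lambda$.*

The proof expresses the volume of a ball as a boundary term, and uses cocompactness to show that this term is arbitrarily small. It is in the spirit of Gromov's estimates for topological submanifolds of Carnot groups [Gro].

*Proof.* Suppose that the action on triples is cocompact.

**Step 1. Coordinates.** Fix distinct $x,y\in\Lambda$. We use the same letters for points and for vectors representing them. The stabilizer of $y$ is $P=L\ltimes N$, where $L$ also fixes $x$. The unipotent radical $N$ acts simply transitively on the set $\mathcal O$ of points transverse to $y$. Its Lie algebra has an $L$-invariant grading $\mathfrak n_1\oplus\mathfrak n_2\oplus\cdots$, where $\dim\mathfrak n_1=n$ and the bracket $\bigwedge^2\mathfrak n_1\to\mathfrak n_2$ is an isomorphism:

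- In case (a), the roots of $\mathfrak n_1$ are the $-e_i$, and those of $\mathfrak n_2$ are the $-e_i-e_j$ with $i<j$.
- In case (b), let $\alpha$ and $\beta$ be the short and long simple roots. The roots of $\mathfrak n_1$ are $-\alpha$ and $-\alpha-\beta$, and the root of $\mathfrak n_2$ is $-2\alpha-\beta$.

Identify $\mathfrak n_1=\mathbb R^n$ and $\mathfrak n_2=\bigwedge^2\mathbb R^n$. For $z=\exp(Z_1+Z_2+\cdots)x$, put $u(z)=Z_1$ and $v(z)=2Z_2$. An element $g\in P$ with $gz_0=x$ is a translation by an element of $N$ followed by an element of $L$. By the Baker–Campbell–Hausdorff formula, there is $A\in\mathrm{GL}_n(\mathbb R)$ with
$$u(gz)=A\bigl(u(z)-u(z_0)\bigr),\qquad v(gz)=(\wedge^2A)\bigl(v(z)-v(z_0)-u(z_0)\wedge u(z)\bigr).\tag{6.1}$$

We claim that $u$ is injective on $\Lambda'\setminus\{y\}$ for every $G$-translate $\Lambda'$ of $\Lambda$ containing $y$.

In case (a), two points with the same $u$-coordinate can be moved by $N$ to $x$ and $\exp(Z_2)x$. The latter is the graph of a skew-symmetric map $x\to y\cong x^*$. Since $n$ is odd, this map has a kernel, so the two planes are not transverse.

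In case (b), the positive weights of $\mathbb R^{3,4}$ are $2\alpha+\beta$, $\alpha+\beta$ and $\alpha$. So $\exp(Z)x\in x+Z_1x+V_\le$, in the notation of §3. The space $V_\le=V_<^\perp$ is nonpositive, because $V_<$ is a totally isotropic $3$-plane. By (3.2), distinct points of $\Lambda'\setminus\{y\}$ have different $Z_1$. This proves the claim.

By invariance of domain, $u$ identifies $\Lambda\setminus\{y\}$ with an open set $\Omega\subset\mathbb R^n$. The coordinate $v$ becomes a continuous map $f:\Omega\to\bigwedge^2\mathbb R^n$. For $a,b\in\Omega$ put
$$f_a(b)=f(b)-f(a)-a\wedge b .$$

**Step 2. Renormalization.** For $z,z'\in\mathcal O$ define
$$D(z,z')=\frac{|\langle z,z'\rangle|}{|\langle z,y\rangle\langle z',y\rangle|}.$$
This function is continuous and symmetric, and it vanishes exactly on nontransverse pairs. It tends to infinity as $z'\to y$, locally uniformly in $z$. Each element of $P$ multiplies $D$ by a constant, and a one-parameter subgroup of $L$ realizes all positive constants.

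We claim that there is a compact set $K\subset G$ with the following property. For all $a\in\Omega$ and $\varepsilon>0$, there is $g\in P$ such that
$$ga=x,\qquad D(g\,\cdot,g\,\cdot)=\varepsilon^{-1}D,\qquad g\Lambda=k\Lambda\ \text{ for some }k\in K.\tag{6.2}$$
By connectedness, choose $b\in\Omega$ with $D(a,b)=\varepsilon$. Use the stabilizer of $\Lambda$ to move $(a,y,b)$ into a fixed compact set of triples. Then move the first two points to $(x,y)$ by an element of a fixed compact subset of $G$. The image $b'$ of $b$ has $D(x,b')$ in a fixed compact subset of $(0,\infty)$, so a bounded element of $L$ makes this value $1$. The composite satisfies (6.2).

Passing to a closed subset of $K$, we may assume that $x,y\in k\Lambda$ for all $k\in K$. For each $R>0$, the set
$$\mathcal K_R=\{w\in K\Lambda\setminus\{y\}:D(x,w)\le R\}$$
is then a compact subset of $\mathcal O$. So $u$ and $v$ are bounded on $\mathcal K_R$, and $D$ is bounded on $\mathcal K_1\times\mathcal K_1$. With (6.2), this gives a constant $\kappa\ge1$ such that
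$$D(b,b')\le\kappa\max\{D(a,b),D(a,b')\}\qquad(a,b,b'\in\Omega).\tag{6.3}$$

By Step 1 and compactness, there is $\delta>0$ such that $|u(w)|>\delta$ whenever $w\in\mathcal K_1$ and $D(x,w)=1$. For $k\in K$, the image under $u$ of $\{w\in k\Lambda\setminus\{y\}:D(x,w)<1\}$ is open and contains $0$. Its boundary consists of images of points with $D(x,w)=1$. So this image contains the closed ball of radius $\delta$ about $0$.

Fix $\varepsilon>0$. For $a\in\Omega$, choose $g$ as in (6.2), let $A$ be its linear part in (6.1), and put
$$A_a=\delta^{-1}A,\qquad E_a(s)=\{b\in\mathbb R^n:|A_a(b-a)|\le s\}.$$
There is $C_1\ge1$, independent of $\varepsilon$ and of the points, such that:

1. $E_a(1)\subset\{b\in\Omega:D(a,b)<\varepsilon\}$, and $|(\wedge^2A_a)f_a|\le C_1$ on $E_a(1)$.
2. If $E_a(1)$ meets $E_b(1)$, then $E_b(1)\subset E_a(C_1)$, and hence $\|A_aA_b^{-1}\|\le C_1$.
3. The diameter of $E_a(1)$ tends to $0$ with $\varepsilon$, uniformly for $a$ in compact subsets of $\Omega$.

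Property 1 follows from the choice of $\delta$, from (6.1), and from the bound for $v$ on $\mathcal K_1$. For property 2, two applications of (6.3) give $D(a,\cdot)\le\kappa^2\varepsilon$ on $E_b(1)$, and $u$ is bounded on $\mathcal K_{\kappa^2}$. Property 3 follows from property 1. Indeed, if $a_i\to a\in\Omega$ and $D(a_i,b_i)\to0$, then $b_i\to a$ by compactness of $\Lambda$ and transversality.

**Step 3. A partition of unity.** We use the standard construction for slowly varying metrics [Hör, §1.4]. Fix closed Euclidean balls $\mathcal B\subset\operatorname{int}\mathcal B'$ with $\mathcal B'\subset\Omega$, and put $s=1/(4C_1)$.

Consider families of points $a_j\in\mathcal B'$ for which the sets $E_{a_j}(s)$ are disjoint. By property 2 and a comparison of volumes, any $E_a(1)$ meets at most $C_2=(C_1^2/s)^n$ of the sets $E_{a_j}(1)$. By compactness, such families have bounded cardinality for fixed $\varepsilon$. Choose a maximal one. For each $a\in\mathcal B'$, the set $E_a(s)$ meets some $E_{a_j}(s)$. Then $|A_{a_j}(a-a_j)|\le s+C_1s\le\frac12$. So the sets $E_{a_j}(\frac12)$ cover $\mathcal B'$.

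Fix a smooth function $\eta:\mathbb R^n\to[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. Put
$$\eta_j(b)=\eta\bigl(A_{a_j}(b-a_j)\bigr),\qquad\psi_j=\eta_j\prod_{i<j}(1-\eta_i),\qquad\psi=\sum_{j:\ E_{a_j}(1)\cap\mathcal B\ne\emptyset}\psi_j .$$
Then $\sum_j\psi_j=1$ on $\mathcal B'$, $\psi\ge0$, and $\psi=1$ on $\mathcal B$. By property 3, $\operatorname{supp}\psi\subset\operatorname{int}\mathcal B'$ for small $\varepsilon$, and
$$\operatorname{vol}(\operatorname{supp}\psi\setminus\mathcal B)\longrightarrow0\qquad(\varepsilon\to0).\tag{6.4}$$
By property 2 and the bound $C_2$, the covectors $d\psi_j\circ A_{a_j}^{-1}$ and $d\psi\circ A_{a_j}^{-1}$ are bounded on $E_{a_j}(1)$, independently of $j$ and $\varepsilon$.

**Step 4. Volume as a boundary term.** Define
$$I_j(b)=(d\psi_j\wedge d\psi)_b\bigl(f_{a_j}(b)\bigr)-(n-1)\,\psi_j(b)\,d\psi_b(b-a_j).$$
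This function is supported in $E_{a_j}(1)$. Evaluate both pairings in the linear coordinates given by $A_{a_j}$. Property 1 and Step 3 show that $|I_j|\le C_3$, with $C_3$ independent of $j$ and $\varepsilon$. At each point at most $C_2$ of the $I_j$ are nonzero, and they all vanish where $d\psi=0$. Hence
$$\Big|\sum_j\int I_j\Big|\le C_2C_3\operatorname{vol}(\operatorname{supp}\psi\setminus\mathcal B).\tag{6.5}$$

We now compute this sum exactly, using $f_{a_j}(b)=f(b)-f(a_j)-a_j\wedge b$. The terms containing $f(b)$ cancel, because $\sum_jd\psi_j=0$ on $\operatorname{supp}\psi$. The constant bivector $f(a_j)$ contributes zero, because $d\psi_j\wedge d\psi$ is the differential of a compactly supported form. For a constant vector $a$, integration by parts gives
$$\int(d\psi_j\wedge d\psi)_b(a\wedge b)\,db=\int\bigl[\partial_a\psi_j\,(b\cdot\nabla\psi)-(b\cdot\nabla\psi_j)\,\partial_a\psi\bigr]\,db=(n-1)\int\psi_j\,\partial_a\psi .$$
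Therefore
$$\sum_j\int I_j=-(n-1)\sum_j\int\psi_j\,\bigl(a_j+(b-a_j)\bigr)\cdot\nabla\psi\,db=-(n-1)\int b\cdot\nabla\psi\,db=n(n-1)\int\psi .$$
The right side is at least $n(n-1)\operatorname{vol}\mathcal B>0$. For small $\varepsilon$ this contradicts (6.4) and (6.5). ∎

### 6.2. Proof of Theorem D

Return to the notation of §3, with $V=W$. By Proposition 3.4 we may assume that $G$ has rank at least $2$. Suppose that $G\ne\mathrm{SO}_0(V)$. Then $\dim V\ge5$, since $\mathfrak{so}(2,2)$ has no proper semisimple subalgebra of real rank two.

By Proposition 3.3, the closed orbit $G_{\mathbb C}[x]$ is open in the complex isotropic quadric $Q$, so it equals $Q$. Since $Q$ has Picard number one, $\mathfrak g_{\mathbb C}$ is simple.

We use the theorem of Onishchik and Demazure [Dem]. A complex simple adjoint group is the full connected automorphism group of each of its flag varieties, with three exceptions:

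- $\mathrm{PSp}_{2r}$ acting on $\mathbb P^{2r-1}$;
- $G_2$ acting on the five-dimensional quadric;
- $\mathrm{SO}_{2r+1}$ acting on the variety of maximal isotropic subspaces, whose connected automorphism group is $\mathrm{PSO}_{2r+2}$.

The quadric $Q$ is not a projective space. In the third case we have $\dim V=2r+2$ and $r(r+1)/2=\dim Q=2r$, so $r=3$. Thus $V_{\mathbb C}$ is the seven-dimensional module of $\mathfrak g_2$ or the spin module of $\mathfrak{so}_7$.

In both cases $\mathfrak g$ is split. Indeed, the only nonsplit real form of rank at least two is $\mathfrak{so}(5,2)$, and its spin module has a two-dimensional highest restricted weight space. Three cases remain.

*The spin module of $\mathfrak{so}(4,3)$.* There is no zero weight, so $p=q=4$. The flag manifold $X$ is equivariantly the space of totally isotropic $3$-planes in $\mathbb R^{4,3}$. The two notions of transversality agree, since each describes the open orbit of pairs. So $\Lambda\cong S^3$ contradicts Theorem 6.1(a).

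*The group $G_2$, with $(p,q)=(3,4)$.* This contradicts Theorem 6.1(b).

*The group $G_2$, with $(p,q)=(4,3)$.* This case was excluded by Li [Li]. It also follows from Theorem 6.1(a). The totally isotropic $3$-plane $V_>$ is invariant under the stabilizer of $[x]$. So there is an equivariant map from $X$ to the space of totally isotropic $3$-planes, sending $[x]$ to $V_>$ and $[y]$ to $V_<$. It preserves transversality, and Theorem 6.1(a) applies to the image of $\Lambda\cong S^3$.

Hence $G=\mathrm{SO}_0(V)$. ∎

### 6.3. Proof of Theorem E

Suppose that $\Gamma<\mathrm{PO}(n+1,n)$ acts properly discontinuously and cocompactly on $\mathbf H^{n+1,n-1}$. By Kassel–Tholozan [KT, Theorem 1.10], $\Gamma$ is hyperbolic, has virtual cohomological dimension $n+1$, and is Anosov with respect to the stabilizer of a totally isotropic $n$-plane.

Its limit set $\Lambda\cong\partial_\infty\Gamma$ thus consists of pairwise transverse points of the space $X$ of case (a), and $\Gamma$ acts cocompactly on its triples. By Bestvina–Mess [BM], $\Lambda$ has topological dimension $n$.

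Fix $y\in\Lambda$. The map $u:\Lambda\setminus\{y\}\to\mathbb R^n$ of §6.1 is injective, since in case (a) the proof of injectivity used only transversality. Some compact subset of $\Lambda\setminus\{y\}$ has dimension $n$, so its image in $\mathbb R^n$ has nonempty interior. Hence $\partial_\infty\Gamma$ has an open subset homeomorphic to $\mathbb R^n$. By [KB, Theorem 4.4], it is then homeomorphic to $S^n$. This contradicts Theorem 6.1(a). ∎
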